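\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
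\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The optimal linear stable range]{The optimal linear stable range for moduli spaces of high dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n>2$ we show that the integral homology of the moduli spaces of manifolds diffeomorphic to $\#^g S^n\times S^n$, relative to a disc, stabilises in a range of slope $2/3$, and that neither the slope nor the constant term of this range can be improved. After inverting $2$ we obtain a range of slope $1$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Harer (\cite{Harer}) showed that the homology of the mapping class group of a surface is independent of the genus $g$ in a range of degrees, and the best such range is now known to have slope $2/3$ (see \cite{GKRW2}). Galatius and Randal-Williams (\cite{GRW12}) found the same phenomenon in every even dimension $2n>4$, in a range of slope $1/2$. We determine the best linear range in these dimensions.

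\begin{definition}
Fix $n>2$. Let $W_{g,1}$ be the complement of an open disc in $\#^g S^n\times S^n$, let $\MM_g=B\mathrm{Diff}^\partial(W_{g,1})$, and let $\MM_{-1}=\emptyset$. Relative homology is formed using the stabilisation map $\MM_{g-1}\to\MM_g$. Put
\[
f(g)=\begin{cases}\lceil 2g/3\rceil&\text{if } n=3,7,\\ \lceil (2g-2)/3\rceil&\text{otherwise.}\end{cases}
\]
\end{definition}

\begin{theorem}\label{thm:main}
For every $n>2$ the following hold.
\begin{enumerate}[(i)]
\item $H_d(\MM_g,\MM_{g-1};\bZ)=0$ for $d<f(g)$.
\item $H_{f(g)}(\MM_g,\MM_{g-1};\bZ)\otimes\bF_2\neq0$ if $n=3,7$ and $g\equiv0\bmod 3$, and also if $n\neq3,7$ and $g\equiv 0,2,3,4,5,7\bmod 12$.
\item $H_d(\MM_g,\MM_{g-1};\bZ[\frac12])=0$ for $d<g$.
\end{enumerate}
\end{theorem}

Thus $H_k(\MM_g)\to H_k(\MM_{g+1})$ is an isomorphism for $k\leq(2g-4)/3$, and for $k\leq g-1$ after inverting $2$. Part (ii) gives infinitely many non-zero groups on the line $3d=2g$ if $n=3,7$, and on the line $3d=2g-2$ otherwise. No better linear bound is therefore possible in (i). We do not determine the first non-zero group for the remaining congruence classes of $g$, and we do not know whether the slope in (iii) is optimal.

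The range in \cite{GRW12} is $k\leq(g-4)/2$. It was improved to $k\le (g-3)/2$ in \cite{GRW18}, which also treats other simply-connected manifolds. To our knowledge the strongest results since then are those of Sierra (\cite{Sierra}), for odd $n$. He proved (i) for $n=3,7$. For the other odd $n$ he obtained slope $2/3$ after inverting $2$, and showed that integrally either slope $1/2$ is optimal or slope $2/3$ holds, leaving open which. Rationally he obtained slope $(3n-6)/(3n-5)$ and conjectured slope at least $1$. Theorem~\ref{thm:main} decides his alternative, proves his conjecture, and includes even $n$.

Together with the calculation of the stable cohomology in \cite{GRW14}, part (iii) doubles the range of \cite[Corollary 1.3]{GRW12}.

\begin{corollary}
Let $\mathcal B$ be the set of monomials of degree greater than $2n$ in $e,p_{n-1},\dots,p_{\lceil (n+1)/4\rceil}$. Then $\bQ[\kappa_c\mid c\in\mathcal B]\to H^*(\MM_g;\bQ)$ is an isomorphism in degrees $*\leq g-1$.
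\end{corollary}

Let $G_g$ be the automorphism group of the quadratic module $H_n(W_{g,1})$. It is $O_{g,g}(\bZ)$ for even $n$, $Sp_{2g}(\bZ)$ for $n=3,7$, and the theta subgroup of $Sp_{2g}(\bZ)$ otherwise. We show that stable ranges of slope at most $1$ pass from these groups to the moduli spaces (Proposition~\ref{prop:compare}), and deduce Theorem~\ref{thm:main} from its arithmetic counterpart.

\begin{theorem}\label{thm:arith}
The statements of Theorem~\ref{thm:main} hold with $BG_g$ in place of $\MM_g$.
\end{theorem}

Our methods use the splitting complexes of Galatius, Kupers and Randal-Williams (\cite{GKRW1}). The main tool, Theorem~\ref{thm:key}, adapts to chain complexes an argument of Miller, Patzt and Petersen (\cite{MPP}) for polynomial coefficient systems. Algebraic splittings are compared with isotropic summands as in van der Kallen and Looijenga (\cite{vdKL}), who treated the symplectic case. The last step uses the stability Hopf algebra of Randal-Williams (\cite{RW}). The idea of finding the algebra $A(1)$ in its dual is due to Wang (\cite{Wang}), who proved in this way that slope $2/3$ is optimal for $GL_g(\bF_2)$, $GL_g(\bZ)$ and $\Aut(F_g)$. The analogue of (iii) for general linear groups is in \cite{KMP,BMS}.

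\section{Techniques}

Categories are $\infty$-categories, colimits are homotopy colimits, and $\mathsf D$ is the derived category of $\bZ$. A complex is \emph{$c$-connective} if its homology vanishes in degrees less than $c$. For a space or category $X$ we put $\hC(X)=\cofib(C_*(X)\to\bZ)$, which is $c$-connective precisely when $X$ is $(c-2)$-acyclic.

We say that a module is \emph{covered} by $N_1,\dots,N_r$ if it has a finite filtration whose successive quotients are quotients of the $N_i$. If a complex has a finite filtration with $c$-connective quotients, then it is $c$-connective, and its $H_c$ is covered by theirs.

\subsection{Categories with complements}

\begin{lemma}\label{lem:filt}
Let $\cJ$ be a category with a bounded integer-valued function $h$ on equivalence classes of objects, which is strictly increased by every non-invertible morphism. Let $\cJ_{<x}\subset\cJ_{/x}$ consist of the non-invertible morphisms. For $F\colon\cJ^{\mathrm{op}}\to\mathsf D$, the complex $\colim F$ has a natural finite filtration with quotients
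\[
\colim_{h(x)=a}\ \hC(\cJ_{<x})\otimes F(x).
\]
\end{lemma}
\begin{proof}
The colimit is built from chains $x_0\to\dots\to x_p$ of non-invertible morphisms, with coefficients in $F(x_p)$. Filter by $h(x_p)$. A chain ending at $x$ is a possibly empty chain in $\cJ_{<x}$.
\end{proof}

\begin{definition}
A \emph{category with complements} is a braided monoidal category $(\cC,\oplus,0)$ with an additive \emph{genus} $g(-)\in\mathbb N$ on equivalence classes of objects, such that
\begin{enumerate}[(i)]
\item $0$ is initial, and non-invertible morphisms strictly increase the genus;
\item for each $U\to V$, the functor sending $X$ to the fibre of $\Map(U\oplus X,V)\to\Map(U,V)$ is represented by an object $V\ominus U$ of genus $g(V)-g(U)$.
\end{enumerate}
For $V\neq0$ let $S(V)\subset\cC_{/V}$ consist of the $U\to V$ with $0<g(U)<g(V)$, and put $\bS(V)=\hC(S(V))[1]$. Put $\bS(0)=\bZ$. We call $\cC$ \emph{spherical up to genus $m$} if $\bS(V)$ is $g(V)$-connective whenever $g(V)\leq m$.
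\end{definition}

If $\cJ$ has an initial object $0$, with complement $\cJ^{\ne0}$, and $F\colon\cJ^{\mathrm{op}}\to\mathsf D$, we write
\[
T_\cJ(F)=\cofib\Big(\colim_{x\neq0}F(x)\lra F(0)\Big),
\]
and we abbreviate this to $T_V(F)$ when $\cJ=\cC_{/V}$. If $V\neq0$ and $F$ is constant then $T_V(F)=0$, because $\cC_{/V}^{\neq0}$ has a terminal object. In general, Lemma~\ref{lem:filt} gives $T_V(F)$ a filtration with quotients
\begin{equation}\label{eq:filt}
\colim_{U\to V,\ g(U)=a}\bS(U)\otimes F(U),\qquad 0\leq a\leq g(V).
\end{equation}

\subsection{Admissible functors}

\begin{definition}
A functor $F\colon(\cC_{/V})^{\mathrm{op}}\to\mathsf D$ is \emph{admissible} if for every $j\geq0$ and every morphism $U_0\oplus\dots\oplus U_j\to V$, the cube
\[
\{1,\dots,j\}\supset I\longmapsto F\Big(U_0\oplus\bigoplus_{i\in I}U_i\Big)
\]
has $j$-connective total cofibre.
\end{definition}

For $U'\to V$, define a functor on $\cC_{/V\ominus U'}$ by
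\[
D_{U'}F(U)=\cofib\big(F(U\oplus U')\to F(U)\big).
\]
Then $F$ is admissible if and only if its values are $0$-connective and $D_{U'}F[-1]$ is admissible for every $U'\neq0$. In that case the restriction of $F$ to $\cC_{/V\ominus U'}$ and the functor $F(-\oplus U')$ are admissible too.

\begin{lemma}\label{lem:closure}
Admissible functors are closed under colimits, extensions and pointwise tensor products.
\end{lemma}
\begin{proof}
Only the last claim needs proof. It follows by induction on $g(V)$, since $D_{U'}(F\otimes G)$ is an extension of $D_{U'}F\otimes G(-\oplus U')$ and $F\otimes D_{U'}G$.
\end{proof}

\begin{theorem}\label{thm:key}
Suppose that $\cC$ is spherical up to genus $m=g(V)$ and that $F$ is admissible. Then $T_V(F)$ is $m$-connective. Moreover $H_m(T_V(F))$ is covered, naturally in $(\cC,V,F)$, by $H_m(\bS(V)\otimes F(V))$ and the groups
\[
H_{m+1}\Big(\colim_{U'\to V,\ g(U')=a}\bS(U')\otimes T_{V\ominus U'}(D_{U'}F)\Big),\qquad 1\leq a\leq m.
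\]
\end{theorem}
\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Let $\cZ$ be the category of triples $(U,U',U\oplus U'\to V)$. The projection $\cZ\to\cC_{/V}$ recording $U'$ is a cartesian fibration with fibres $\cC_{/V\ominus U'}$. The subcategory $\cZ^{\neq0}$ is the union of the upward closed subcategories $\{U\neq0\}$ and $\{U'\neq0\}$, so a colimit over it is the corresponding pushout. Computing colimits fibrewise, we obtain for any $G\colon\cZ^{\mathrm{op}}\to\mathsf D$
\begin{equation}\label{eq:fubini}
T_\cZ(G)\simeq T_V\big(U'\mapsto T_{V\ominus U'}(G(-,U'))\big).
\end{equation}
The same holds with the two variables exchanged.

Consider the cofibre sequence $G_1\to G_2\to G_3$ with
\[
G_1(U,U')=F(U\oplus U'),\qquad G_2(U,U')=F(U),\qquad G_3(U,U')=D_{U'}F(U).
\]
The functors $U\mapsto(U,0)$ and $(U,U')\mapsto U\oplus U'$ preserve non-zero objects and compose to the identity. Hence $T_V(F)$ is a retract of $T_\cZ(G_1)$.

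The functor $G_2$ is constant in $U'$, so $T_{V\ominus U}(G_2(U,-))$ vanishes unless $U\to V$ is invertible. By \eqref{eq:fubini} and \eqref{eq:filt} we get $T_\cZ(G_2)\simeq\bS(V)\otimes F(V)$, which is $m$-connective.

By the same two formulas, $T_\cZ(G_3)$ is filtered with quotients the colimits in the statement, the term $a=0$ being zero. For $a\geq1$ the complex $\bS(U')$ is $a$-connective, and $T_{V\ominus U'}(D_{U'}F)$ is $(m-a+1)$-connective by induction. So $T_\cZ(G_3)$ is $(m+1)$-connective, and both claims follow from the long exact sequence.
\end{proof}

\section{Algebra}\label{sec:algebra}

We consider quadratic modules $(M,\lambda,\alpha)$, as in \cite[\S3]{GRW12}, of the following four types.
\begin{itemize}
\item[(O)] Even symmetric forms over $\bZ$, with $\alpha(v)=\lambda(v,v)/2$.
\item[(Sp)] Alternating forms over $\bZ$, with $\alpha=0$.
\item[($\Theta$)] Alternating forms over $\bZ$, with a quadratic refinement $\alpha\colon M\to\bF_2$.
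\item[(F)] Quadratic forms over $\bF_2$.
\end{itemize}
The first three occur for $n$ even, $n=3,7$, and the other odd $n$ respectively. The last is auxiliary.

Fix a type, let $H$ be the hyperbolic plane, and let $G_g=\Aut(H^g)$. Let $\cA$ be the category of modules isomorphic to some $H^g$, and form-preserving maps. The orthogonal complement of $H^a\subset H^g$ is isomorphic to $H^{g-a}$, by the classification of symplectic forms, of their quadratic refinements, and of even unimodular forms of signature zero. So $\cA$ is a category with complements, and $S(L)$ is the poset of proper non-zero hyperbolic submodules of $L$.

Let $L\in\cA$ have genus $g$, and let $\cT(L)$ be the poset of non-zero summands $V\subset L$ on which $\lambda$ and $\alpha$ vanish. Any basis of such a $V$ extends to a hyperbolic basis of $L$. Hence $V^\perp=M\oplus V$ with $M$ hyperbolic of genus $g-\rk V$. Hence also the stabiliser of $V$ maps onto $GL(V)$, and its pointwise stabiliser induces all of $\Aut(M)\ltimes\Hom(M,V)$ on $V^\perp$.

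\begin{proposition}\label{prop:building}
The complex $\hC(\cT(L))$ is $g$-connective.
\end{proposition}
\begin{proof}
Except in type ($\Theta$), this is the Solomon--Tits theorem for the isotropic subspaces of a split form over $\bQ$ or $\bF_2$. In type ($\Theta$), assume $g\geq2$, write $\cT=\cT(L)$, and let $\cT'\supset\cT$ be the poset obtained by ignoring $\alpha$. As $\cT'$ is $(g-2)$-acyclic, it suffices to show that $H_i(\cT',\cT)=0$ for $i<g-1$ and that $\partial\colon H_{g-1}(\cT',\cT)\to\widetilde H_{g-2}(\cT)$ is zero.

Let $V\in\cT'\setminus\cT$ have rank $p$, and put $\cT_V=\{K\in\cT\mid K\subset V\}$. The function $\alpha|_V$ is linear and non-zero. Annihilators identify $\cT_V^{\mathrm{op}}$ with the poset of proper summands of $V^*$ whose reduction modulo $2$ contains $\alpha|_V$. Rationally, these are exactly the proper non-zero subspaces spanned by subsets of $\{\phi\in V^*\mid\phi\equiv\alpha|_V \bmod 2\}$. The proper part of the lattice of flats of a rank $p$ matroid is $(p-3)$-acyclic (\cite{Folkman}; for an infinite matroid, pass to the colimit over finite spanning subsets). So $\hC(\cT_V)$ is $(p-1)$-connective.

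Filter $C_*(\cT',\cT)$ by the rank of the smallest member of a flag which is not in $\cT$. The quotients are sums of the complexes $\hC(\cT_V)\otimes\hC(\cT'_{>V})$. Here $\cT'_{>V}$ is the symplectic building of $V^\perp/V$, so the quotients are $(g-1)$-connective. This proves the first claim.

By Gunnells' theorem (\cite{Gunnells}), the top homology of $\cT'_{>V}$ is generated by the apartments of integral symplectic bases of $V^\perp/V$. Lift such a basis to $V^\perp$. By adding a vector $v\in V$ with $\alpha(v)=1$ where necessary, we may assume that the lifts form a hyperbolic basis of a submodule $L''$. The apartment then lifts to a cycle $b$ in $\cT(L'')$, and $V$ is a Lagrangian of $L'=(L'')^\perp\cong H^p$.

Direct sum maps the join $\cT'(L')*\cT'(L'')$ to $\cT'$. For a $(p-2)$-cycle $a$ in $\cT_V$, let $Ca$ be its cone with vertex $V$. Then $Ca*b$ is a relative cycle with boundary $a*b$, and its leading term in our filtration is $\pm a\otimes b$. Such cycles therefore generate $H_{g-1}(\cT',\cT)$. It remains to see that $\cT_V\to\cT(L')$ is null-homotopic.

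Choose a symplectic basis $v_i,w_i$ of $L'$ such that the $v_i$ span $V$, with $\alpha(v_1)=1$ and $\alpha(v_i)=0$ for $i>1$. Replacing $w_i$ by $w_i+v_i$ if necessary, we have $\alpha(w_i)=0$ for $i>1$. Also $\alpha(w_1)=0$, because this is the Arf invariant of $L'$. So the $w_i$ span an element $V'\in\cT(L')$. Consider the poset of pairs $(K,K')$ with $K\in\cT_V$ and $K'$ a non-zero summand of $K^\perp\cap V'$. For each $K$ there is a largest $K'$, so the projection to $\cT_V$ is an equivalence. The inequalities $K\leq K\oplus K'\geq K'\leq V'$ in $\cT(L')$ give the null-homotopy.
\end{proof}

Put $\St(L)=H_g(\bS(L))$. For $V\in\cT(L)$ of rank $p$, the poset $\cT(L)_{<V}$ is the Tits building of $GL(V)$, and we write $\St^{GL}(V)=H_{p-1}(\hC(\cT(L)_{<V}))$. Write $V^\perp=M\oplus V$ with $M$ of genus $m$. Let $P(M;V)$ be the poset of non-zero hyperbolic submodules of $M\oplus V$, and put $\St(M;V)=H_m(\hC(P(M;V)))$. In particular $\St(0;V)=\bZ$. Finally, let $I(U)$ be the augmentation ideal of the group ring $\bZ[\Hom(U,V)]$.

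\begin{theorem}\label{thm:alg}
The category $\cA$ is spherical up to any genus. Furthermore,
\begin{enumerate}[(i)]
\item for $g\geq2$, the module $\St(L)$ is covered by the modules
\[
\bigoplus_{V\in\cT(L),\ \rk V=p}\St^{GL}(V)\otimes\St(V^\perp/V;V),\qquad 1\le p\le g;
\]
\item for $m\geq1$, the module $\St(M;V)$ is covered by modules of the form
\[
\bigoplus_{U\subset M,\ g(U)=a}\St(U)\otimes I(U)\otimes\St(M\ominus U;V),\qquad 1\le a\le m.
\]
\end{enumerate}
These coverings are equivariant for $\Aut(L)$ and $\Aut(M)\ltimes\Hom(M,V)$ respectively, and are natural for the forgetful functor from type $(\Theta)$ to type $(\mathrm{Sp})$.
\end{theorem}
\begin{proof}
Every category with complements is spherical up to genus $1$. Let $g\geq2$ and assume that $\cA$ is spherical up to genus $g-1$.

First let $M$ have genus $m<g$. An element of $P(M;V)$ is the graph of a homomorphism $U\to V$, for a non-zero hyperbolic $U\subset M$. Thus $\hC(P(M;V))\simeq T_M(F)$, where $F(U)=\bZ[\Hom(U,V)]$. If $m\geq1$ this also equals $T_M(I)$, since $F/I$ is constant. We have
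\[
D_{U'}I\simeq D_{U'}F\simeq I(U')\otimes F[1],
\]
so $F$ and $I$ are admissible by induction on $m$. Theorem~\ref{thm:key} shows that $\hC(P(M;V))$ is $m$-connective, and applied to $I$ it gives (ii).

Now let $Z\subset S(L)\times\cT(L)$ be the poset of orthogonal pairs $(U,V)$. It is the homotopy colimit of $U\mapsto\cT(U^\perp)$ over $S(L)^{\mathrm{op}}$, and also of $V\mapsto P(V^\perp/V;V)$ over $\cT(L)^{\mathrm{op}}$. By Lemma~\ref{lem:filt}, the cofibres of $C_*(Z)\to C_*(S(L))$ and of $C_*(Z)\to C_*(\cT(L))$ are filtered by sums of the complexes
\[
\hC(S(U))\otimes\hC(\cT(U^\perp))\qquad\text{and}\qquad\hC(\cT(L)_{<V})\otimes\hC(P(V^\perp/V;V))
\]
respectively. All of these are $(g-1)$-connective, by the inductive hypothesis, Proposition~\ref{prop:building}, the Solomon--Tits theorem and the previous paragraph. As $\cT(L)$ is $(g-2)$-acyclic, it follows that $Z$ and $S(L)$ are $(g-3)$-acyclic, and that the maps
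\[
H_{g-1}(\cT(L),Z)\lra\widetilde H_{g-2}(Z)\lra\widetilde H_{g-2}(S(L))=\St(L)
\]
are surjective. This completes the induction and proves (i).
\end{proof}

Write $\Delta_g=\St(H^g)_{G_g}$ for the coinvariants.

\begin{corollary}\label{cor:coinv}
In the three integral types, $\Delta_g[\frac12]=0$ for $g\geq2$. In all types $\Delta_2\otimes\bF_2$ has dimension at most $1$, and in type $(\mathrm{Sp})$ it is zero.
\end{corollary}
\begin{proof}
Over a Euclidean ring, the $GL(V)$-coinvariants of $\St^{GL}(V)$ vanish when $\rk V\geq2$ (\cite{LS}). This disposes of the term $p=g$ in (i). For the other terms it suffices to show that, for $m\geq1$, the coinvariants of $\St(M;V)$ under $\Aut(M)\ltimes\Hom(M,V)$ vanish after inverting $2$. In the summand of (ii) indexed by $U$, the subgroup $\Aut(U)\ltimes\Hom(U,V)$ acts only on $\St(U)\otimes I(U)$, with coinvariants $(\St(U)\otimes\Hom(U,V))_{\Aut(U)}$. This group is killed by $2$, since $-1\in\Aut(U)$ acts trivially on $S(U)$.

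For $g=2$ only the term $p=1$ remains. The poset $P(H;V)$ is the discrete set $\Hom(H,V)$, so $\St(H;V)=I(H)$ and $\Delta_2$ is a quotient of $\Hom(H,V)_{G_1}$. This is cyclic, since $G_1$ interchanges the two basis vectors up to sign, and it is zero for $G_1=SL_2(\bZ)$.
\end{proof}

\begin{corollary}\label{cor:onto}
The map from $\Delta_g$ of type $(\Theta)$ to $\Delta_g$ of type $(\mathrm{Sp})$ is surjective.
\end{corollary}
\begin{proof}
The symplectic group acts transitively on refinements $\alpha$ of Arf invariant zero. So it suffices to show that the modules $\St(L)$ and $\St(M;V)$ of type (Sp) are spanned by the images of their analogues of type ($\Theta$), as $\alpha$ ranges over such refinements of $L$ or $M$. This is clear for $\St(H)$ and $\St(0;V)$.

We proceed by induction on the genus, treating $\St(L)$ before $\St(M;V)$ in each genus. By naturality it is enough to check the claim for the covering modules in Theorem~\ref{thm:alg}. In (i), a refinement of $V^\perp/V$ is induced by one of $L$ which vanishes on $V$. In (ii), refinements of $U$ and of $M\ominus U$ may be added.
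\end{proof}

\section{Topology}

\begin{definition}
Let $\cW$ be the topological category whose objects are manifolds diffeomorphic to some $W_{g,1}$, with a marked collared disc $D^{2n-1}$ in the boundary. Its morphisms are the embeddings which preserve the marked disc and the germ of its collar.
\end{definition}

Boundary connected sum along the marked discs makes $\cW$ an $E_{2n-1}$-monoidal category with unit $0=W_{0,1}$. Wall's construction (\cite{Wall}, \cite[\S4]{GRW12}) gives a monoidal functor $\pi\colon\cW\to\cA$, $U\mapsto(H_n(U),\lambda,\alpha)$, where $\cA$ has the type determined by $n$.

\begin{lemma}\label{lem:W}
The category $\cW$ is a category with complements, and every morphism $\pi U\to\pi V$ is induced by an embedding $U\to V$.
\end{lemma}
\begin{proof}
For the second claim, represent the image of a hyperbolic basis by embedded spheres with trivial normal bundles. Remove excess intersections by the Whitney trick, and join the resulting plumbings to the marked disc. This is the construction in the proof of \cite[Lemma 4.3]{GRW12}, and it works in any stably parallelisable $(n-1)$-connected target.

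The object $0$ is initial because spaces of collars are contractible. An embedding between objects of equal genus has an $h$-cobordism as its complement, so it is invertible up to isotopy. For general $U\to V$, isotopy extension identifies the fibre of $\Map(U\oplus X,V)\to\Map(U,V)$ with the space of embeddings of $X$ into the complement of a shrunken copy of $U$. This complement is $(n-1)$-connected, stably parallelisable, bounded by a sphere, and has quadratic module $H^b$ with $b=g(V)-g(U)$. It therefore contains $W_{b,1}$, and is diffeomorphic to it by the $h$-cobordism theorem.
\end{proof}

Given $\phi\colon\pi V\to\pi W$ and $U\to V$, let $E_\phi(U)\subset\Map(U,W)$ be the space of embeddings which induce $\phi|_{\pi U}$. The next proof follows the discretisation method of \cite[Theorem 4.6]{GRW12}.

\begin{proposition}\label{prop:disj}
The functor $C_*(E_\phi)$ on $\cW_{/V}$ is admissible.
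\end{proposition}
\begin{proof}
Let $U_0\oplus\dots\oplus U_j\to V$ be given, with $j\geq1$. The associated cube of spaces fibres over $E_\phi(U_0)$, and its fibres are cubes of the same kind for $W\ominus U_0$. We may thus assume $U_0=0$, and must show that
\[
X=\colim_{\emptyset\neq I\subset\{1,\dots,j\}}E_\phi\Big(\bigoplus_{i\in I}U_i\Big)
\]
is $(j-2)$-connected.

Choose disjoint discs $d_1,\dots,d_j$ in the marked disc of $W$. Let $E_i$ be the space of embeddings $U_i\to W$ which induce $\phi|_{\pi U_i}$, send the marked disc to $d_i$ in the standard way, and send the rest to the interior. We say that its elements have \emph{colour} $i$. Fix a \emph{core} in $U_i$, consisting of the marked disc, $g(U_i)$ disjoint copies of $S^n\vee S^n$, and arcs joining the wedge points to the disc, such that $U_i$ can be shrunk into any neighbourhood of it. Then $X\simeq|X_\bullet|$, where $X_p$ is the space of $(p+1)$-tuples of embeddings with strictly increasing colours and disjoint cores.

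Each $E_i$ is second countable. By transversality we may therefore choose countable dense subsets $E_i^0\subset E_i$ such that any two chosen cores are in general position: the spheres of each are transverse to the spheres of the other and miss its arcs. Let $X^0_\bullet$ be the semisimplicial set of those simplices whose vertices lie in these subsets. For a possibly empty simplex $z$ of $X_\bullet$, let $X^0(z)\subset |X^0_\bullet|$ be the flag complex on the vertices whose colours and cores are disjoint from those of $z$.

We claim that \emph{if $i$ is not a colour of $z$, then any finite set of vertices of $X^0(z)$, none of colour $i$, has a common neighbour of colour $i$ in $X^0(z)$.} Let $K$ be the union of the cores of these vertices and of $z$. Its spheres meet one another in finitely many points. Take an element of $E_i$, which exists by Lemma~\ref{lem:W}, and put its core in general position with respect to $K$. By orthogonality, each of its spheres has algebraic intersection number zero with each sphere of $K$. As $W$ is simply-connected and $2+n<2n$, there are Whitney discs which avoid all other parts of $K$ and of the new core. The Whitney trick makes the new core disjoint from $K$, and a small perturbation then puts the embedding in $E_i^0$. This proves the claim.

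A flag complex with $r$ colours and this property is $(r-2)$-connected. Indeed, the link of a vertex of the last colour has the same property for $r-1$ colours, so it is $(r-3)$-connected by induction. A sphere of dimension at most $r-2$ can therefore be pushed off all vertices of the last colour, after which it lies in the link of one of them. Thus $|X_\bullet^0|$ is $(j-2)$-connected, and $X^0(z)$ is $(j-p-3)$-connected for $z\in X_p$.

Let $D_{p,q}\subset X_p\times X^0_q$ be the open subspace of pairs with disjoint colours and disjoint cores. By \cite[Corollary 2.8]{GRW12}, the realisation of such an open family of semisimplicial subsets, with $c$-connected fibres, maps $(c+1)$-connectedly to its base. So $|D_{p,\bullet}|\to X_p$ is $(j-p-2)$-connected, and hence $|D_{\bullet,\bullet}|\to|X_\bullet|$ is $(j-2)$-connected. The two simplices of a pair in $D_{p,q}$ together span a simplex of $X_\bullet$. Linear interpolation in that simplex shows that this map factors up to homotopy through $|X^0_\bullet|$. Hence $X$ is $(j-2)$-connected.
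\end{proof}

For $L\in\cA$ let $\cW_{/L}$ be the category of pairs $(U,\pi U\to L)$. A morphism $\phi\colon L\to\pi W$ defines a functor $E_\phi$ on $\cW_{/L}$ as before.

\begin{proposition}\label{prop:descent}
Suppose that $\cW$ is spherical up to genus $m=g(L)\geq1$. Then $T_{\cW_{/L}}(C_*E_\phi)$ is $m$-connective, and $\hC(\cW_{/L}^{\neq0})$ is $(m+1)$-connective.
\end{proposition}
\begin{proof}
Let $B\subset\cW_{/L}$ be the groupoid of objects of genus $m$, and put
\[
Y(U)=\colim_{V'\in B}\Map_{\cW_{/L}}(U,V').
\]
This space is non-empty by Lemma~\ref{lem:W}, so the simplicial space $[q]\mapsto Y(U)^{q+1}$ has contractible realisation. Let $F$ be $C_*E_\phi$ or the constant functor $\bZ$. Then $T_{\cW_{/L}}(F)$ is the realisation of
\[
[q]\longmapsto T_{\cW_{/L}}\big(F\otimes C_*(Y)^{\otimes(q+1)}\big)\simeq\colim_{V\in B}T_V\big(F\otimes C_*(Y)^{\otimes q}\big).
\]
On $\cW_{/V}$, each functor $\Map_{\cW_{/L}}(-,V')$ is of the kind treated in Proposition~\ref{prop:disj}. So $F\otimes C_*(Y)^{\otimes q}$ is admissible by Lemma~\ref{lem:closure}, and every term is $m$-connective by Theorem~\ref{thm:key}. If $F=\bZ$ then the term $q=0$ vanishes, so the realisation $\hC(\cW_{/L}^{\neq0})$ is $(m+1)$-connective.
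\end{proof}

\begin{theorem}\label{thm:geo}
The category $\cW$ is spherical up to any genus. Hence $\hC(\cW_{/L}^{\neq0})$ is $(g(L)+1)$-connective for every $L\neq0$.
\end{theorem}
\begin{proof}
Let $W$ have genus $g\geq2$, and assume that $\cW$ is spherical up to genus $g-1$. Consider $\pi\colon S(W)\to S(\pi W)$. For $L\in S(\pi W)$, with inclusion $\phi$, the comma category $\pi/L$ has $\hC(\pi/L)\simeq T_{\cW_{/L}}(C_*E_\phi)$. This is $g(L)$-connective by Proposition~\ref{prop:descent}. By Lemma~\ref{lem:filt} for $S(\pi W)^{\mathrm{op}}$, the cofibre of $C_*(S(W))\to C_*(S(\pi W))$ is filtered by sums of the complexes $\hC(S(L^\perp))\otimes\hC(\pi/L)$. By Theorem~\ref{thm:alg} these are $(g-1)$-connective and $S(\pi W)$ is $(g-3)$-acyclic. So $S(W)$ is $(g-3)$-acyclic.
\end{proof}

\section{Bar resolutions and stability}

Let $k$ be $\bZ$, $\bZ[\frac12]$ or $\bF_p$. Let $\bR$ and $\bA$ be the $k$-chains on the groupoids of equivalences of $\cW$ and $\cA$. These are algebras graded by genus, with $\bR_0\simeq\bA_0\simeq k$, and $\bA=\bigoplus_gC_*(BG_g;k)$ is an $E_\infty$-algebra. Write $\bR/\sigma$ and $\bA/\sigma$ for the cofibres of left multiplication by the object of genus $1$. The homology of $(\bA/\sigma)_g$ is $H_*(G_g,G_{g-1};k)$.

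Taking successive complements identifies a chain of morphisms with an ordered decomposition. It thereby identifies the nerves of our slice categories with bar constructions (compare \cite[\S17]{GKRW1}), and gives
\begin{equation}\label{eq:bar}
(k\otimes_\bA k)_g\simeq\big(\bS(H^g)\otimes k\big)_{hG_g},\qquad
(k\otimes_\bR\bA)_g\simeq\big(\hC(\cW^{\neq0}_{/H^g})\otimes k\big)_{hG_g}.
\end{equation}

\subsection{Comparison with the arithmetic groups}

\begin{proposition}\label{prop:compare}
Let $c\colon\mathbb N\to\bZ$ satisfy $c(g)\leq c(g-1)+1$, and suppose that $H_d(G_g,G_{g-1};k)=0$ whenever $d<c(g)$. Then $H_d(\MM_g,\MM_{g-1};k)=0$ whenever $d<c(g)$, and
\[
H_{c(g)}(\MM_g,\MM_{g-1};k)\lra H_{c(g)}(G_g,G_{g-1};k)
\]
is surjective.
\end{proposition}
\begin{proof}
Filtering by the genus of generators gives the left $\bR$-module $\bA$ a filtration with quotients $\bR\otimes(k\otimes_\bR\bA)_a$, of which the first is $\bR$. So the cofibre of $(\bR/\sigma)_g\to(\bA/\sigma)_g$ is filtered with quotients
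\[
(\bR/\sigma)_{g-a}\otimes(k\otimes_\bR\bA)_a,\qquad 1\leq a\leq g.
\]
The second factor is $(a+1)$-connective by \eqref{eq:bar} and Theorem~\ref{thm:geo}. By induction on $g$ the first is $c(g-a)$-connective, and $c(g-a)+a+1\geq c(g)+1$. This proves both claims with $\bR/\sigma$ in place of the moduli spaces.

Let $\overline\MM_g$ be the classifying space of the monoid of self-embeddings of $W_{g,1}$ in $\cW$, so that $\bR_g=C_*(\overline\MM_g;k)$. Every such embedding is isotopic to a diffeomorphism fixing the whole boundary, because $\#^gS^n\times S^n$ has trivial inertia group (\cite{Kosinski}). The Weiss fibre sequence (\cite[Theorem 4.17]{Kupers}) then exhibits $\MM_g\to\overline\MM_g$ as a principal fibration with connected fibre $\MM_0$, compatibly with stabilisation. By the relative Serre spectral sequence, $H_d(\MM_g,\MM_{g-1};k)\to H_d(\overline\MM_g,\overline\MM_{g-1};k)$ is an isomorphism for $d\leq c(g)$.
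\end{proof}

\subsection{The spectral sequence}

Now let $k=\bF_p$, and let $\cA$ have any of the four types. The cohomology $\cH=H^*(k\otimes_\bA k)$ is a connected cocommutative Hopf algebra of finite type, bigraded by genus $g$ and cohomological degree $t$. By \eqref{eq:bar} and Theorem~\ref{thm:alg} it vanishes for $t<g$. Its diagonal is therefore a sub-Hopf algebra $\cD$, with $\cD_g=\Hom(\Delta_g,k)$. This is the dual of the stability Hopf algebra of \cite{RW}.

Concretely, $\St(L)$ is the group of cycles in the free abelian group on the ordered decompositions of $L$ into hyperbolic planes. The product of $\cD$ is dual to deconcatenation, and its coproduct $\psi$ is dual to the shuffle product. The generator $x\in\cD_1$ satisfies $x^2=0$, since the coefficients of a reduced $0$-cycle sum to zero. The $\cH$-module $H^*(k\otimes_\bA\bA/\sigma)$ is $N=k[x]/(x^2)$.

Let $\Gamma\subset\cD$ be a sub-Hopf algebra containing $x$, and let $Q$ be the kernel of $\cH\otimes_\Gamma k\to k$. Give $\Ext^{s}_\Gamma(N,k)$ in internal degree $(g,t)$ the bidegree $(g,d)=(g,t-s)$. Give the dual of $Q^{g,t}$ the bidegree $(g,t-1)$, and put
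\[
E(\Gamma)=\Ext_\Gamma(N,k)\otimes\bigoplus_{j\geq0}(Q^\vee)^{\otimes j}.
\]
By \cite[Theorem 4.4]{MM}, $\cH$ is free over $\Gamma$. In particular,
\begin{equation}\label{eq:Q}
\text{if $\Gamma_g=\cD_g$ for all $g<r$, then $Q^\vee$ lies in bidegrees with $d\geq\tfrac{r-1}{r}\,g$.}
\end{equation}
If $\Gamma=\cD$, then $Q^\vee$ lies in bidegrees with $d\geq g\geq1$. The following is a version of Adams' method for proving vanishing lines (\cite{Adams}).

\begin{lemma}\label{lem:ss}
If $E(\Gamma)_{g,d}=0$ then $H_d(G_g,G_{g-1};k)=0$. If $E(\Gamma)_{g,d-1}=0$ then $H_d(G_g,G_{g-1};k)$ surjects onto $\Ext_\Gamma(N,k)_{g,d}$.
\end{lemma}
\begin{proof}
For an $\cH$-module $N'$ there is an exact sequence
\[
0\lra Q\otimes N'\lra\cH\otimes_\Gamma N'\lra N'\lra0.
\]
Splicing these gives a spectral sequence from $\bigoplus_j\Ext^{s-j}_\Gamma(Q^{\otimes j}\otimes N,k)$ to $\Ext^s_\cH(N,k)$, whose edge homomorphism is restriction to $\Gamma$. Filtering $Q^{\otimes j}$ by degree shows that its first page is bounded in each bidegree by $E(\Gamma)$.

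Next, the cobar resolution of $\bA/\sigma$ along $\bA\to k$ gives the Eilenberg--Moore spectral sequence
\[
\Ext_\cH(N,k)_{g,d}\Longrightarrow H_d(G_g,G_{g-1};k).
\]
Its differentials increase $t$, so the classes with $t=g$ are never hit. Restriction to $\Gamma$ factors through the projection to these classes.

Both spectral sequences converge, because only $s\leq g$ occurs in genus $g$. All differentials preserve $g$ and lower $d$ by one. This proves the first claim. If $E(\Gamma)_{g,d-1}=0$ then no differential leaves bidegree $(g,d)$, so the composite of the edge homomorphisms is surjective.
\end{proof}

For $\Gamma=k[x]/(x^2)$ we have $\Ext_\Gamma(N,k)=k$. The first spectral sequence in this proof, applied with $\cD$ in place of $\cH$, then shows that $\Ext_\cD(N,k)$ vanishes for $2d<g$. Consequently
\begin{equation}\label{eq:half}
E(\cD)_{g,d}=0\ \text{ for }2d<g,\qquad E(\cD)_{g,d}=\Ext_\cD(N,k)_{g,d}\ \text{ for }2d=g.
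\end{equation}

\subsection{The prime 2}

Let $k=\bF_2$. Let $s\colon Sp_4(\bF_2)\to\bF_2$ be the sign of the action on the six quadratic refinements of Arf invariant one. These form two triples, according to which summand of $H\oplus H$ has Arf invariant one. So $s$ restricts to the sign of each factor $Sp_2(\bF_2)\cong\Sigma_3$, and $s$ is non-zero on the element $\tau$ which swaps the summands.

Let $\delta(\gamma)=\rk(\gamma+1)\bmod2$ be the Dickson invariant, a character of each $O^+_{2g}(\bF_2)$ which is additive under direct sums. The character $\chi=s+\delta$ of $O_4^+(\bF_2)$ vanishes on $O_2^+(\bF_2)\times O_2^+(\bF_2)$, and $\chi(\tau)=1$.

In types (O), ($\Theta$) and (F) we regard $\chi$ as a function on $S(H^2)=G_2/(G_1\times G_1)$. Summing it over a reduced $0$-cycle defines $y\in\cD_2$. As $y$ is non-zero on the shuffle product $[1]-[\tau]$, we have
\[
\psi(y)=y\otimes1+x\otimes x+1\otimes y,
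\]
and $y$ spans $\cD_2$ by Corollary~\ref{cor:coinv}.

In any type, $S(H^3)$ is a connected graph. The group $G_3$ acts on it with an edge as fundamental domain, with vertex stabilisers $G_1\times G_2$ and $G_2\times G_1$ and edge stabiliser $G_1^3$. Its loops are thus given by relations $\gamma_1\cdots\gamma_r=1$ in which each $\gamma_i$ lies in one of the two vertex stabilisers. The functionals $xy$ and $yx$ apply $y$ to the links of the two kinds of vertices. So the value of $q=xy+yx$ on such a loop is
\begin{equation}\label{eq:q}
q(\gamma_1,\dots,\gamma_r)=\sum_i\chi(\gamma_i),
\end{equation}
where $\chi$ is evaluated on the factor $G_2$.

Let $A(1)=\bF_2\langle x,y\rangle/(x^2,\,y^2+xyx)$ be the sub-Hopf algebra of the Steenrod algebra generated by $x=\mathrm{Sq}^1$ and $y=\mathrm{Sq}^2$.

\begin{proposition}\label{prop:A1}
In types $(\mathrm O)$, $(\Theta)$ and $(\mathrm F)$, the elements $x,y\in\cD$ generate a copy of $A(1)$.
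\end{proposition}
\begin{proof}
We first show that $q\neq0$. Map $GL_3(\bZ)$ to $G_3$ by acting on a Lagrangian and on its dual. The restriction of $\chi$ to $GL_2(\bF_2)\cong\Sigma_3$ is the sign, since $\chi(\tau)=1$. The relation
\[
e_{12}\,e_{23}\,e_{12}^{-1}\,e_{23}^{-1}=(23)\,e_{12}\,(23)
\]
among elementary and permutation matrices has seven letters, each with $\chi=1$. So $q\neq0$ by \eqref{eq:q}. Neither $xy$ nor $yx$ is primitive, so it follows that they are linearly independent.

The primitives of $A(1)$ are spanned by $x$ and $q$, and a map of connected Hopf algebras which is injective on primitives is injective. It therefore remains to prove that $y^2=xyx$. Since $x$ and $y$ are pulled back along reduction modulo $2$, we may work in type (F).

We have $G_3=O_6^+(\bF_2)\cong\Sigma_8$, with transvections corresponding to transpositions (see \cite{Atlas}). The subgroup $G_1\times G_1\subset G_2$ is generated by two disjoint transpositions. It detects the basis $w_1^2,w_2$ of $H^2(\Sigma_8;\bF_2)$ given by Stiefel--Whitney classes of the permutation representation. So $H_2(G_2;\bF_2)\to H_2(G_3;\bF_2)$ is onto. As $G_2\cong\Sigma_3\wr\Sigma_2$, the map on $H_1$ is a surjection $\bF_2^2\to\bF_2$. Hence $H_2(G_3,G_2;\bF_2)=\bF_2$. By \eqref{eq:half} and Lemma~\ref{lem:ss}, this group surjects onto
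\[
\Ext_\cD(N,k)_{3,2}=(\cD_3/\langle xy\rangle)^\vee.
\]
So $xy$ and $yx$ form a basis of $\cD_3$.

Next, the action on the $E_8$ lattice modulo $2$ gives a central extension
\[
1\lra\{\pm1\}\lra W(E_8)\lra O_8^+(\bF_2)=G_4\lra1,
\]
and the non-singular vectors correspond to pairs of opposite roots (see \cite{Atlas}). The extension does not split, because the only non-trivial character of $W(E_8)$ is the determinant and $\det(-1)=1$. It does split over the stabiliser of a non-singular vector, by means of the stabiliser of a root, and hence over $G_3$. Therefore $H_2(G_4,G_3;\bF_2)\neq0$. By \eqref{eq:half} and Lemma~\ref{lem:ss}, $\Ext_\cD(N,k)_{4,2}\neq0$.

This says that a minimal resolution of $N=\cD/\cD_{\geq2}$ has a second syzygy in degree $4$. The minimal generators of the left ideal $\cD_{\geq2}$ in degrees at most $3$ are $y$ and $yx$. So there is a non-trivial linear relation between $y\cdot y$ and $x\cdot yx$. Both elements have reduced coproduct $q\otimes x+x\otimes q\neq0$, so the relation is $y^2=xyx$.
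\end{proof}

\begin{proposition}\label{prop:E1}
In type $(\mathrm{Sp})$ there is a $z\in\cD_3$ such that $x$ and $z$ generate an exterior Hopf algebra $\Lambda[x,z]$.
\end{proposition}
\begin{proof}
Use $s$ also for its restriction to $Sp_2(\bF_2)$. The characters $s+s$ of $G_1\times G_2$ and of $G_2\times G_1$ agree on $G_1^3$, so they define a character of the amalgamated product. The fundamental group of $S(H^3)$ is the kernel of the map from that product to $G_3$. Restricting to it gives an element $z\in\cD_3$.

On the theta subgroups we have $s=\chi+\delta$ on $G_2$ and $s=\delta$ on $G_1$, and $\delta$ extends to $G_3$. By \eqref{eq:q}, the image of $z$ in type ($\Theta$) is therefore $q$. The map from $\cD$ of type (Sp) to $\cD$ of type ($\Theta$) is injective by Corollary~\ref{cor:onto}. The claim follows, since $x$ and $q$ generate an exterior sub-Hopf algebra of $A(1)$.
\end{proof}

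\subsection{Homological stability}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
Arithmetic groups have finitely generated homology, so it suffices to work with coefficients in each $\bF_p$.

For odd $p$, Corollary~\ref{cor:coinv} gives $\cD=k[x]/(x^2)$. Then $E(\cD)$ vanishes for $d<g$, and Lemma~\ref{lem:ss} proves (iii). As $f(g)\leq g$, it also proves (i) at odd primes.

Let $p=2$ and $n\neq3,7$, and take $\Gamma=A(1)$. The groups $\Ext_{A(1)}(N,\bF_2)$ form the well known Adams $E_2$-term for $ko\wedge S/2$ (\cite{Adams}; see also \cite{Wang}). In our grading they are one-dimensional in the bidegrees
\[
(g,d)=(0,0),\ (2,1),\ (3,2),\ (4,2),\ (5,3),\ (7,4)
\]
and their translates by non-negative multiples of $(12,8)$, and zero otherwise. Each of these bidegrees has $d=f(g)$. By \eqref{eq:Q} with $r=3$, it follows that $E(\Gamma)$ vanishes for $3d<2g-2$, that is, for $d<f(g)$. The first part of Lemma~\ref{lem:ss} gives (i), and the second part shows that $H_{f(g)}(G_g,G_{g-1};\bF_2)\neq0$ for the values of $g$ in (ii).

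Let $p=2$ and $n=3,7$, and take $\Gamma=\Lambda[x,z]$. Then $\Ext_\Gamma(N,\bF_2)$ is polynomial on a class of bidegree $(3,2)$. As $\cD_2=0$ by Corollary~\ref{cor:coinv}, we may again apply \eqref{eq:Q} with $r=3$. So $E(\Gamma)$ vanishes for $3d<2g$, and we conclude in the same way.

In both cases (i) identifies $H_{f(g)}(G_g,G_{g-1};\bF_2)$ with $H_{f(g)}(G_g,G_{g-1};\bZ)\otimes\bF_2$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Theorem~\ref{thm:arith} with Proposition~\ref{prop:compare}. Taking $k=\bZ$ and $c=f$ gives (i) and (ii), and taking $k=\bZ[\frac12]$ and $c(g)=g$ gives (iii).
\end{proof}

\end{document}
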